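\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\cbar}{\widehat{\mathbb C}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\G}{\Gamma}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{Realization of branched coverings\\ with prescribed small Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider branched coverings of the sphere whose critical orbits are finite or are captured by polynomial-like restrictions. When the core entropy of the restrictions is below an explicit bound, we prove that the covering is equivalent to a rational map if and only if it has no Thurston obstruction and no Levy arc. The small Julia sets may contain Cremer points or Siegel disks of any rotation number, or be infinitely renormalizable. An example shows that the criterion can fail when the bound is attained.

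As a consequence, a primitive Fatou domain of a post-critically finite rational map can be tuned with every polynomial of small core entropy. If the domain is surrounded by a preimage of a small Julia set of zero entropy, it can be tuned with every polynomial with connected Julia set.
\end{abstract}
\maketitle

\section{Introduction}
Thurston's theorem \cite{DH93} uses multicurves to decide which post-critically finite (PCF) branched coverings of the sphere are rational. It has been extended to critical orbits converging to attracting or parabolic cycles \cite{CT11,ZJ,CT18}, and to certain maps with rotation domains of bounded type \cite{Z,W}. In these results the infinite critical orbits follow an explicit model.

Multicurves also cut a map into simpler pieces \cite{P}. Cui, Peng and Tan \cite{CPT} obtained renormalizations from Cantor multicurves, and Cui, Yang and Yang \cite{CYY} showed that one coiling curve suffices. The opposite problem, which goes back to McMullen (see \cite[\S1]{W}), is to combine given pieces into a rational map. For PCF pieces Thurston's theorem applies. In this paper we treat polynomial-like pieces for which no model of the post-critical set is available. We begin with the definitions.

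Let $F$ be a quasiregular map of $\cbar$ of degree at least two. Let $V_1,\dots,V_k$ be Jordan domains with disjoint closures, and let $U_i\Subset V_i$ be Jordan domains such that $F:U_i\to V_{j(i)}$ is proper and holomorphic. Assume that the degree around every cycle of $i\mapsto j(i)$ is at least two. Let $K$ be the set of points whose orbits stay in $\bigcup U_i$.

\begin{defi}
The triple $(F,K,P)$ is a {\bf combination} if $K$ contains the critical points in $\bigcup U_i$, $P$ is a finite set disjoint from $\bigcup\ol{V_i}$, and $K\cup P$ contains $F(P)$ and all critical values of $F$. We put $p=\#P$ and $X=\cbar\sm(K\cup P)$, and require $k\ge1$ and $k+p\ge3$.
\end{defi}

Each $K_i=K\cap U_i$ is a full continuum. A rational map $f$ {\bf realizes} $F$ if $\phi_0\circ F=f\circ\phi_1$ for quasiconformal homeomorphisms $\phi_0,\phi_1$ which are isotopic rel $K\cup P$, coincide near $K$, and satisfy $\bar\partial\phi_0=0$ a.e.\ on $K$. The given polynomial-like maps are then hybrid equivalent to renormalizations of $f$. We say that $F$ has {\bf hyperbolic orbifold} unless it is PCF with parabolic orbifold. This is automatic if there are more than four post-critical points.

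A Jordan curve in $X$ is {\bf essential} if each of its sides contains at least two points of $K\cup P$. In particular, a curve parallel to some $K_i$ is essential. A finite family of disjoint, non-isotopic essential curves has the transition matrix $a_{\gamma\beta}=\sum_\delta 1/\deg(F:\delta\to\beta)$, where $\delta$ runs over the components of $F^{-1}(\beta)$ isotopic to $\gamma$ in $X$. The family is a {\bf Thurston obstruction} if the leading eigenvalue is at least one.

An {\bf arc} is a path $(0,1)\to X$ with both ends tending to $K$. Arcs are considered up to proper homotopy. An arc is {\bf essential} if it cannot be homotoped into a small neighborhood of $K$. An essential arc $\alpha$ is a {\bf Levy arc} (compare \cite{DHS}) if $F^q(\alpha)$ is an arc homotopic to $\alpha$ for some $q\ge1$. Neither kind of obstruction involves the dynamics on $K$.

Let $g$ be a polynomial of degree $d$ with connected Julia set. Following Thurston, its {\bf core entropy} is
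$$h(g)=\log d\cdot\dim_H\{\theta:\text{ the ray of angle $\theta$ lands together with another ray}\}.$$
For PCF polynomials this is the entropy on the Hubbard tree. The core entropy of a cycle of $q$ components of $K$ is the maximum of $h(g)/q$ over the straightenings $g$ of its first-return maps.

\begin{thm}\label{thm:main}
Let $(F,K,P)$ be a combination with hyperbolic orbifold. Suppose that every cycle of $K$ has core entropy less than
$$\frac{\log2}{3k+2p-6}.$$
Then $F$ is realized by a rational map if and only if it has no Thurston obstruction and no Levy arc. The rational map is unique up to M\"obius conjugation.
\end{thm}

Nothing is assumed about rotation numbers, recurrence, local connectivity or area. For quadratic polynomials, the core entropy vanishes on the closed main molecule of the Mandelbrot set and is small near it \cite{BS}. Thus the theorem covers all quadratic polynomials with a Siegel or Cremer fixed point, the Feigenbaum polynomial, and all nearby parameters in the Mandelbrot set. The entropy hypothesis cannot be dropped.

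\begin{thm}\label{thm:sharp}
There is a combination with hyperbolic orbifold, no Thurston obstruction, no Levy arc, and core entropy equal to $\log2/(3k+2p-6)$, which is not realized by any rational map.
\end{thm}

We prove a more flexible statement. An essential arc $\alpha$ is {\bf $s$-simple} if $\alpha,F(\alpha),\dots,F^s(\alpha)$ avoid $P$, and the essential arcs contained in these paths are homotopic to pairwise disjoint simple arcs.

\begin{defi}
Let $N_s-1$ be the least number of components of $F^{-s}(K)$ met by an $s$-simple arc, with $N_s=\infty$ if there is no such arc. The {\bf pull-off exponent} of $F$ is $\omega(F)=\sup_s s^{-1}\log N_s$. A component of $F^{-t}(K)$ is {\bf light} if it is eventually mapped to a cycle of core entropy less than $\omega(F)$.
\end{defi}

\begin{thm}\label{thm:general}
Let $(F,K,P)$ be a combination with hyperbolic orbifold, no Thurston obstruction and no Levy arc. Suppose that, for some $t$, every $t$-simple arc meets a light component of $F^{-t}(K)$. Then $F$ is realized by a rational map, unique up to M\"obius conjugation.
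\end{thm}

Let $R$ be a PCF rational map with post-critical set $P_R$, where $\#P_R\ge3$. A fixed Fatou domain $D$ of degree $d$ is {\bf primitive} if $\ol D$ is the filled Julia set of a polynomial-like restriction of $R$ and meets $P_R$ only at its center. The coiled Fatou domains of \cite{CYY} are primitive. So are the fixed Fatou domains of hyperbolic PCF maps with Sierpi\'nski carpet Julia sets; see Lemma 4.2 and the proof of Theorem 1.5 in \cite{CYY}.

\begin{thm}\label{thm:tuning}
Let $D$ be a primitive Fatou domain of $R$, and let $g$ be a polynomial of degree $d$ with connected Julia set. The tuning of $R$ with $g$ in $D$ exists in each of the following cases.
\begin{itemize}
\item[(1)] $h(g)<\log2/(2\#P_R-5)$.
\item[(2)] $g$ is arbitrary, and $R$ has a cycle $K^\flat$ of disjoint polynomial-like filled Julia sets of zero core entropy, disjoint from $\ol D$, with the following property. For some component $K'\not\subset K^\flat$ of an iterated preimage of $K^\flat$, the component of $\cbar\sm K'$ containing $D$ meets $P_R\cup K^\flat$ only at the center of $D$.
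\end{itemize}
\end{thm}

For $d=2$ and $\#P_R=3$, case (1) covers the whole Mandelbrot set except $c=-2$, by \cite{MS}. Case (2) applies to a domain coiled by a zero-entropy polynomial, provided that this polynomial comes from a polynomial-like restriction whose filled Julia set is disjoint from $\ol D$. In that situation it extends \cite[Theorem 5.2]{CYY} from PCF polynomials to the whole connectedness locus.

Pieces that are not PCF have been combined in several earlier works. Cui and Tan \cite[Theorem 9.1]{CT11} glue arbitrary pieces into a map with disconnected Julia set. Douady and Hubbard \cite{DH85} and Shen and Wang \cite{SW} tune \emph{polynomials} with arbitrary polynomials, and Wu and Zhang \cite{WZ} glue non-renormalizable polynomials. The closest result is due to Dudko and Luo \cite{DL}. On the closure of a carpet hyperbolic component of disjoint type, they realize the closed main cardioid by renormalizations. They also report an approach of Kahn to the boundedness of all carpet components, based on the degeneration around small Julia sets.

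We apply Thurston's pullback to $F$, as is done for polynomials in \cite{SW}. Wide rectangles, the fact that they do not cross, and the pulling off of arcs come from Kahn's work \cite{Kahn}; see also \cite{DL}. The main new step compares two growth rates. If the small Julia sets approach each other, a wide rectangle appears between them. After $m$ iterations its leaves are stretched by a factor of about $e^{\omega m}$, and this forces them to spread over as many sheets of the iterate (\S\ref{sec:bounds}). On the other hand, they all cross a preimage of a small Julia set of entropy $h$, which allows only about $e^{hm}$ sheets (\S\S\ref{sec:disks}--\ref{sec:entropy}).

\section{Pullback of a combination}
\subsection{Obstructions}
We use the marked form of \cite[Theorem B.4]{McM}; see \cite{CT11,W}.

\begin{thm}[\bf McMullen]\label{thm:mcm}
Let $f$ be a rational map and $M$ a closed forward invariant set containing its post-critical set. If a multicurve in $\cbar\sm M$ has leading eigenvalue at least one, then $f$ is PCF of signature $(2,2,2,2)$, or one of the curves is isotopic in $\cbar\sm M$ to a curve in a rotation domain.
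\end{thm}

\begin{lem}\label{lem:nec}
A realized combination with hyperbolic orbifold has no Thurston obstruction and no Levy arc.
\end{lem}
\begin{proof}
We may assume that $F$ is rational. The boundary of a rotation domain lies in $K\cup P$. So the domain contains orbits that stay close to $K$, and hence it is contained in $K$. Theorem \ref{thm:mcm} excludes Thurston obstructions.

An essential arc $\alpha$ joins two lifts of collars $V_i\sm K_i$ in the universal cover of $X$. Let $l(\alpha)$ be the hyperbolic distance between them. Suppose that $F^q(\alpha)$ is an arc, and lift a segment realizing $l(F^q(\alpha))$ by $F^q$. By the Schwarz lemma the lift is not longer. It joins the strictly smaller collars $U_i\sm K_i$. Hence $l(\alpha)<l(F^q(\alpha))$, and $\alpha$ is not a Levy arc.
\end{proof}

\begin{lem}\label{lem:omega}
If $F$ has no Levy arc and $s_0=3k+2p-6$, then $N_{s_0}\ge2$. In particular $\omega(F)\ge\log2/s_0$.
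\end{lem}
\begin{proof}
By Euler's formula, $X$ carries at most $s_0$ disjoint non-homotopic essential simple arcs. If an $s_0$-simple arc $\alpha$ avoids $F^{-s_0}(K)$, then $\alpha,\dots,F^{s_0}(\alpha)$ are essential arcs. Two of them are homotopic, which gives a Levy arc.
\end{proof}

\subsection{Wide rectangles}\label{sec:rect}
Until the end of \S\ref{sec:real}, $F$ satisfies the hypotheses of Theorem \ref{thm:general}. After an isotopy, $F$ is holomorphic near the critical cycles in $P$. Choose $s$, an integer $2\le N\le N_s$, and $\sigma$ such that
\begin{equation}\label{eq:sigma}
\text{every light cycle has core entropy less than }\sigma,\qquad \sigma<s^{-1}\log N.
\end{equation}
Fix a multiple $b\ge\max(t,k)$ of $s$ and of the periods of all cycles of $K$. The constants $C,c>0$ depend only on these data, and $C_m$ may also depend on $m$. The {\bf width} of a path family is the reciprocal of its extremal length.

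Let $\kappa$ be the maximal dilatation of $F$. Let $\varphi_n$ be the quasiconformal map that has the Beltrami coefficient of $F^n$ and fixes three chosen points of $K$. It is conformal near $K$. The maps
$$H_n^j=\varphi_{n-j}\circ F^j\circ\varphi_n^{-1}$$
are rational, and $\psi_n=\varphi_n\circ\varphi_{n-1}^{-1}$ is $\kappa$-quasiconformal. We write $X^n,K^n,K^n_i,P^n$ for the images of $X,K,K_i,P$ under $\varphi_n$.

Write the annular cover of $X^n$ associated with $K^n_i$ as $\{x+iy:0<y<1\}/\ell_{n,i}\mathbb Z$, with $K^n_i$ at the bottom. The {\bf funnels} $\{y<1/2\}$ embed disjointly in $X^n$. Put
$$W_n=\max_{j\le n}\Big(1+\sum_i\ell_{j,i}\Big).$$
The top of an annular cover contains open intervals that cover the ideal boundary of $X^n$. Fix $L=2\kappa^b$. Call $x$ {\bf deep} if $x+i$ lies in such an interval, at distance at least $L$ from its ends. The vertical segment over a deep point is a {\bf leaf}, and the leaves over an interval form a {\bf rectangle}. Leaves project to essential arcs. Sets of leaves are measured by $dx$. The next lemma is a form of the thin-thick decomposition in \cite{Kahn}.

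\begin{lem}\label{lem:thin}
\begin{itemize}
\item[(1)] The non-deep set has measure at most $C$ and at most $C$ components.
\item[(2)] Each rectangle embeds in $X^n$, and the union of all leaves projects at most two-to-one.
\item[(3)] The essential arcs of $X^n$ have width at most $W_n$. Those not homotopic to a leaf have width at most $C$.
\end{itemize}
\end{lem}
\begin{proof}
Work in the universal cover, where the bottom has harmonic measure $1-y$. If $x$ is not deep, every top interval has harmonic measure at most $y-c$ at $x+iy$ for $1/2\le y\le3/4$. So for $1/2<y<(1+c)/2$ the bottom has the largest harmonic measure, and it is less than $1/2$. Modulo $\ell_{n,i}$, such points project injectively into the convex core, whose area is $2\pi(k+p-2)$. This bounds the measure in (1). The number of components is bounded since each deep interval is flanked by non-deep intervals of length $L$.

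Over a deep point of a top interval $I$, the rest of the top has harmonic measure less than $\min(y,1-y)/3$. So $I$ and the bottom are the two intervals of largest harmonic measure. This gives (2).

For the first part of (3), use the metric $|dz|$ on the funnels. For the second, an essential arc crosses an annular cover, and is homotopic to a leaf unless it meets a non-deep column. Use the metric $|dz|$ on the $1$-neighborhood of the non-deep columns, and push it forward to $X^n$.
\end{proof}

A leaf of $X^n$ is {\bf $m$-good} if, for all $j\le m$, its image under $H_n^j$ avoids $P^{n-j}$ and every essential arc in this image is homotopic to a leaf of $X^{n-j}$.

\begin{lem}\label{lem:good}
The leaves that are not $m$-good have measure at most $C_m$. If $r\le b$ and $j+r\le m$, every essential arc in the $H_n^j$-image of an $m$-good leaf is $r$-simple.
\end{lem}
\begin{proof}
The first claim follows by pulling back the metrics of Lemma \ref{lem:thin}(3). In the universal cover, the paths joining the two boundary intervals of a leaf have width at least $2L$. After a $\kappa^b$-quasiconformal change this width is at least $2$. Two linked pairs of intervals cannot both have width greater than $1$. So leaves at times differing by at most $b$ are homotopic in $X$ to disjoint simple arcs.
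\end{proof}

\section{Nested disks}\label{sec:disks}
In this section we compare a neighborhood of $K^n$ with the plane of a fixed polynomial. It is essential that the estimates are linear in $W_n$. Fix a periodic component $K_i$, and let $d\ge2$ be the degree of $F^b$ near it.

\begin{lem}\label{lem:room}
There are disks $B_n=K_i^n\cup\{y<y_n\}$, with $y_n\le1/2$, such that the component $B'_n$ of $(H_n^b)^{-1}(B_{n-b})$ containing $K^n_i$ satisfies $B'_n\Subset B_n$ and $\md(B_n\sm\ol{B'_n})\ge c/W_n$.
\end{lem}
\begin{proof}
Write $H=H_n^b$, $\ell=\ell_{n,i}$ and $\ell^-=\ell_{n-b,i}$. Let $X'$ be the component of $H^{-1}(X^{n-b})$ adjacent to $K^n_i$. Its annular cover has coordinate $x'+iy'$ and circumference $\ell'=d\ell^-$. We have $X'\ne X^n$, since a surface of negative Euler characteristic has no self-covering of degree greater than one. The inclusion lifts to a holomorphic map $\iota$ between the annular covers. The function $v=y'-y\circ\iota$ is harmonic, positive, and zero at the bottom. Put $\eps(x')=v(x'+i/2)$. By reflection and Harnack's inequality, $\log\eps$ is uniformly Lipschitz and $v\asymp y'\eps(x')$ for $y'\le7/8$.

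Let $E=H^{-1}(K^{n-b})\sm K^n$. Since $N_s\ge2$, Lemmas \ref{lem:thin} and \ref{lem:good} give a constant $w\ge1$ such that every $x$ outside a set of measure $w-1$ carries a leaf meeting $E$. Set $y_n=Y(\ell_{n,i})$, where $Y(\ell)=\frac12\min(1,\ell/10w)^\delta$ and $\delta>0$ is small.

{\bf Case 1: $\ell\le10w$.} If $\ell^-\le3\ell/4$, then $y\le y'<(3/4)^\delta Y(\ell)$ on $B_n'$. Otherwise $\ell'\ge3\ell/2$, so the mean of $\eps$ is $(1-\ell/\ell')/2\ge1/6$. Since $\ell^-\le\kappa^b\ell$, the length $\ell'$ is bounded, and $v\ge cy'$. Hence $y\le(1-c)\kappa^{b\delta}Y(\ell)$ on $B'_n$. For small $\delta$, the modulus is at least $cY(\ell)/\ell\ge c$ in both situations.

{\bf Case 2: $\ell>10w$.} A path from $\{y'=1/2\}$ to $\{y=1/2\}$ crosses the band $1/2<y'<1/2+c\eps(x')$. The metric $|dz'|/\eps(x')$ on this band shows that these paths have width at most $C\int dx'/\eps(x')$. We must bound the integral by $CW_n$. The set where $\eps\ge\eps_0$ contributes at most $\ell'/\eps_0\le CW_n$.

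Take $\eps_0$ small, and let $\eps(x'_0)<\eps_0$. Then $\iota$ is close to a translation on $\{|x'-x'_0|\le4w,\ |y'|\le5/6\}$. Lift everything to the strip, and consider the window $|x-\iota(x'_0)|\le w$. The image of $\iota$ avoids $E$, so $E$ meets the window only in $\{y>3/4\}$. Choose a compact subset $E_0$ of $E$ in the window which meets the leaves over a set $\Sigma$ of measure at least $1$. For $x\in\Sigma$, let $\eta(x)$ be the distance from the top to the highest point of $E_0$ over $x$.

Let $u$ be the balayage of $1-y$ onto $E_0$ in the strip. It is the Green potential of a measure $\mu$ on $E_0$, it satisfies $u\le1-y$, and equality holds quasi-everywhere on $E_0$. The maximum principle gives $(y+u)\circ\iota\le y'$. The Green function with pole $\iota(x_0'+i/2)$ is at least $c(1-y)$ on $E_0$. Therefore
$$\eps(x'_0)\ge c\int(1-y)\,d\mu=c\int u\,d\mu\ge c\int|\nabla u|^2\ge c\int_\Sigma\eta\,dx.$$
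The last inequality holds because $u$ drops from $\eta(x)$ to $0$ along a segment of length $\eta(x)$. By Cauchy--Schwarz, $1/\eps(x'_0)\le C\int_\Sigma dx/\eta$.

The last integral is the width of the vertical segments from $E_0$ to the top. Each of them joins two different components of $H^{-1}(K^{n-b})$, so its image contains an essential arc. Now sum over a maximal $3w$-separated set of such points $x_0'$. The windows are disjoint, so Lemma \ref{lem:thin}(2),(3) bounds the sum by $CW_n$.
\end{proof}

Let $\zeta$ be a hybrid conjugacy from $F^b$ near $K_i$ to a polynomial $g$, an iterate of the straightened first-return map. Let $G$ be the Green function of $g$ and $\VV=\{G<1\}$.

\begin{prop}\label{prop:disks}
For all $n$ and $i$ there are disks $K^n_i\subset U^n_i\Subset V^n_i\Subset B^n_i$. The $B^n_i$ are disjoint and avoid $P^n$, and the two annuli between these disks have moduli at least $c/W_n$. For periodic $K_i$ there are continuous Sobolev maps $\pi_n:\ol{V^n_i}\to\ol\VV$ with the following properties.
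\begin{itemize}
\item[(1)] $\pi_n=\zeta\circ\varphi_n^{-1}$ near $K^n_i$, $\pi_n^{-1}(K(g))=K^n_i$, and $\pi_n:\partial V^n_i\to\partial\VV$ is a homeomorphism.
\item[(2)] $H_n^b:U^n_i\to V^{n-b}_i$ is proper, and $g\circ\pi_n=\pi_{n-b}\circ H_n^b$ on $U^n_i$.
\item[(3)] $\int|D\pi_n|^2\le CW_n$.
\end{itemize}
If $W_n$ is bounded, the $\pi_n$ can be chosen to be uniformly quasiconformal homeomorphisms.
\end{prop}
\begin{proof}
For a strictly preperiodic component, pull back by $H_n^b$ the disks of its periodic image. So let $K_i$ be periodic, drop the index $i$, and take $B^n=B_n$. For $n<b$ choose any smooth $U^n\Subset B^n$. For $n\ge b$ let $U^n$ be the pullback of $V^{n-b}$.

Uniformize $B^n\sm\ol{U^n}$ as a cylinder with angle coordinate $\theta_n\in\mathbb R/\mathbb Z$. Its height $m_n$ is at least $c/W_n$ by Lemma \ref{lem:room}. Put $t_n=\min(1,m_n/3)$, and let $V^n$ be the union of $\ol{U^n}$ and the part of the cylinder below height $t_n$.

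We require the external angle of $\pi_n$ on $\partial V^n$ to be $\theta_n$. For $n<b$ take any quasiconformal map satisfying this and (1). For $n\ge b$, conditions (1) and (2) define $\pi_n$ on $U^n$ by lifting. Its angle $\theta'$ on $\partial U^n$ is a branch of $\theta_{n-b}\circ H_n^b/d$. This function extends to the pullback of the collar between heights $t_{n-b}$ and $2t_{n-b}$, which lies in $B^n\sm U^n$. Let $\chi'$ decrease linearly from $1$ to $0$ across that collar, and let $\chi$ do the same across $V^n\sm U^n$. Both $\theta'$ and $\theta_n$ are monotone of degree one on $\partial U^n$. After rotating $\theta_n$, a real lift of $\theta'-\theta_n$ therefore has absolute value at most $1$ there. On $V^n\sm U^n$ let $G\circ\pi_n$ be linear in the height, and let the angle be
$$\theta_n+\chi\chi'\max\big(-1,\min(1,\theta'-\theta_n)\big).$$
The energy of this extension is at most $C(1/t_n+1/t_{n-b})\le CW_n$.

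By Koebe's theorem, on $\ol\VV\sm g^{-1}(\VV)$ the sum of $|(g^{-j})'|^2$ over all inverse branches is at most $C\operatorname{area}(g^{-j}(\VV)\sm g^{-j-1}(\VV))$. So the energy of $\pi_n$ on the $j$-th annulus is at most $CW_n$ times this area. On the remaining innermost disk, $\pi_n$ is a homeomorphism of bounded dilatation. Summing gives (3).

If $W_n$ is bounded, then $c\le t_n\le1$. By reflection and Koebe's theorem, $d\theta'/d\theta_n$ is bounded above and below on $\partial U^n$. Linear interpolation between the boundary values is then uniformly quasiconformal, and so are its lifts.
\end{proof}

\section{Core entropy and lifts of paths}\label{sec:entropy}
In this section $g$ is any polynomial of degree $d$ with connected Julia set, and $\VV=\{G<1\}$. A {\bf chord} is a path in $\ol\VV$ with endpoints on $\partial\VV$ that avoids the critical values of $g^m$. A lift of a chord by $g^i$ has {\bf level} $i$, and its endpoints have two external angles. Given a partition of the circle into two intervals, count the lifts of $\beta$ of level $m$ with one angle in each interval. Let $\sep_m(\beta)$ be the maximum of this number over all partitions.

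\begin{lem}\label{lem:count}
For $\lambda>h(g)$ there are $\eta,C>0$ with the following property. If $\Lambda\ge1$ and a chord $\beta$ has at most $\Lambda$ lifts of diameter greater than $\eta$ at each level $i\le m$, then $\sep_m(\beta)\le C\Lambda e^{\lambda m}$.
\end{lem}
\begin{proof}
Give an interval $J=[jd^{-r},(j+1)d^{-r}]$ of level $r\ge1$ the weight $8dr e^{-\lambda r}$. Call a finite family of such intervals of total weight at most $1/4$ a {\bf small cover}. Since $\lambda>h(g)$, every compact set of biaccessible angles lies in the interior of a small cover. So does every single angle.

Let $Q_J$ be the set of points with angle in $J$ and $d^{-r-1}\le G\le d^{-r}$. By Koebe's theorem, $\sum_J(\diam Q_J)^2<\infty$. Call $J$ {\bf bad} if $r\ge r_0$ and $\diam Q_J>e^{-\lambda r/4}$. There are at most $Ce^{\lambda r/2}$ bad intervals of level $r$, so their total weight is at most $1/4$ when $r_0$ is large. An angle is {\bf $i$-regular} if it lies in no bad interval of level at most $i$. Let $\Theta$ be the compact set of limits of $i$-regular angles as $i\to\infty$. The rays with angles in $\Theta$ land uniformly, so their landing points vary continuously.

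The angles of $\Theta$ landing at a given point lie in the interior of a small cover. By compactness there are $\eta_0>0$ and finitely many small covers with the following property for all large $i$. For each $z\in K(g)$, one of these covers contains every $i$-regular angle whose point of potential $d^{-i}$ is within $\eta_0$ of $z$.

Let $0<\delta<1/(4d)$. Call a lift with angles $\theta,\theta'$ {\bf wide} if $|\theta-\theta'|\ge\delta$, and {\bf narrow} otherwise. Close a narrow lift of level $i$ to a loop: follow the two rays out to potential $\max(d^{-i},|\theta-\theta'|)$, and join them by the short equipotential arc. The lift {\bf surrounds} $z$ if $z$ lies in the polynomial hull of this loop. Choose $\delta$ so small that the added path has diameter at most $\eta_0/2$ when $i$ is large and both angles are $i$-regular. By compactness again, there are $\eta\le\eta_0/2$ and a small cover containing the angles of every wide lift of large level $i$, with $i$-regular angles and diameter at most $\eta$.

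A {\bf type} is either the property of being wide or the property of surrounding a given point of $K(g)$. The image of a wide lift is wide or surrounds a critical value, for otherwise its loop would lift to a closed loop. The image of a lift surrounding $z$ is wide or surrounds $g(z)$, by the maximum principle. So the images under $g^r$ of the lifts of one type belong to at most $2dr$ types.

Let $a_i$ be the largest number of lifts of level $i$ of one type. Let $i$ be large. A lift of that type and of diameter at most $\eta$ has an angle in an interval $J$ of level $r\le i$, which is bad or belongs to the small cover of the type. The interval $J$ and the image under $g^r$ determine the lift up to four choices. Hence, for the type realizing $a_i$,
$$a_i\le\Lambda+\sum_J8d\,r(J)\,a_{i-r(J)}.$$
The total weight is at most $1/2$, so induction gives $a_i\le C\Lambda e^{\lambda i}$.

A lift counted by $\sep_m$ is wide, or its short interval of angles contains one of the two division points. In the second case, iterate it until it becomes wide or reaches level $0$. That image and the division point determine the lift. Thus $\sep_m(\beta)\le2+2\sum_{i\le m}a_i$.
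\end{proof}

Let $\Omega\Subset\operatorname{int}K(g)$ be a forward invariant neighborhood of the finite superattracting cycles, empty if there are none. Define a metric on $\VV$ by
$$\varrho_m(z)^2=\sum_{i=0}^m\ \sum_{g^i(z')=z}|(g^i)'(z')|^{-2}.$$
Its area is at most $Cm$. By Minkowski's inequality, at each level the squares of the lengths of the lifts of a path $\beta$ add up to at most $(\len_{\varrho_m}\beta)^2$.

\begin{prop}\label{prop:count}
For $\lambda>h(g)$ there is $C$ such that every chord $\beta$ avoiding $\Omega$ satisfies
$$\sep_m(\beta)\le Ce^{\lambda m}(1+\len_{\varrho_m}\beta).$$
\end{prop}
\begin{proof}
Choose $\eps>0$ with $\lambda-2\eps>h(g)$, and let $\eta$ be given by Lemma \ref{lem:count} for $\lambda-2\eps$. We may assume that $m$ is large. We claim that each $z\in\beta$ can be joined to $\partial\VV$ by a segment that has at most $Cme^{\eps m}$ lifts of diameter greater than $\eta/3$ at each level.

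Put $r=\exp(-e^{\eps m})$. We first pull back the disk $D(z,r)$, in the manner of \cite{DPU}. A backward orbit of $z$ stays outside $\Omega$. Returns to a small neighborhood of a non-periodic critical point are far apart. So, given $\eps'>0$, there is a neighborhood of the critical set which the orbit visits at most $\eps'm+C$ times in $m$ steps. At such a visit a small diameter $\Delta$ becomes at most $C\Delta^{1/d}$, and at the other steps at most $C\Delta$. Hence the pullbacks satisfy
$$\log(1/\diam)\ge d^{-\eps'm-C}e^{\eps m}-Cm.$$
If $\eps'\log d<\eps$, their diameters are less than $\eta/6$. Outside $D(z,r)$, Cauchy--Schwarz in polar coordinates gives a radial segment, avoiding the critical values, whose squared $\varrho_m$-length is at most $Cm\log(1/r)=Cme^{\eps m}$. This proves the claim.

Cut $\beta$ into at most $1+\len_{\varrho_m}\beta$ pieces of length at most $1$, and complete them to chords by these segments. Lemma \ref{lem:count} applies to each with $\Lambda=Cme^{\eps m}$. Since $\sep_m$ is subadditive under concatenation, the proposition follows.
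\end{proof}

\section{A priori bounds}\label{sec:bounds}
\begin{thm}\label{thm:bounds}
The sequence $W_n$ is bounded.
\end{thm}
Throughout this section $m\ge3b$ is a multiple of $b$, $n\ge m$, and $H=H_n^m$.

\subsection{Layers}
A {\bf layer} of a rectangle is a continuum in it that joins the two vertical sides. Disjoint layers are ordered from bottom to top. Let $Z$ be a continuum disjoint from $K^n$. Each component of the intersection of $Z$ with a rectangle is all of $Z$ or meets a vertical side. Consequently:
\begin{itemize}
\item[$(*)$] A compact union of such components projects to at most two intervals, and contains a layer over each of them.
\end{itemize}

\begin{lem}\label{lem:layers}
Every rectangle of $X^n$ can be divided into at most $C_m$ rectangles with the following property, apart from some of total width at most $C_m$. Each has at least $N^{m/s}-1$ disjoint layers in $H^{-1}(K^{n-m})$, and consecutive layers lie in different components of this set.
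\end{lem}
\begin{proof}
We argue by induction on the multiples $j$ of $s$. Suppose that a rectangle has layers $L_1<\dots<L_r$ in $(H_n^j)^{-1}(K^{n-j})$, with consecutive ones in different components. Let $L_0$ and $L_{r+1}$ be its horizontal sides, and let $O_l$ be the region between $L_l$ and $L_{l+1}$. Call a component of $(H_n^{j+s})^{-1}(K^{n-j-s})$ {\bf new} if it is not a component at step $j$.

An $m$-good leaf contains a segment in $O_l$ which $H_n^j$ maps to an essential arc. Indeed, an inessential arc cannot lift to a path joining different components, and for $j=0$ the leaf itself is essential. By Lemma \ref{lem:good} this arc is $s$-simple, so the segment meets at least $N-1$ new components. Subdivide the rectangle at the ends of the intervals given by $(*)$ for the parts of the new components in each $O_l$. Discard the pieces with no $m$-good leaf in their interior. In every remaining piece, choose for each $l$ layers in $O_l$ from $N-1$ different new components.

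In such a piece, list in order the chosen new layers and all crossing components of the old ones. Label each by the layer it comes from. All $(r+1)N-1$ labels occur. Where the label changes, the two neighbors are not separated by another old layer. So they come from consecutive old layers, or from an old and a new layer, or from two new layers in one $O_l$. In each case they lie in different components. Taking one member from each run of equal labels gives at least $(r+1)N-1$ layers as required.
\end{proof}

\subsection{Long leaves occupy many sheets}\label{sec:tube}
We use Strebel's theorem \cite[Theorem 21.1]{St}, applied to the double. On a bordered surface of finite type and negative Euler characteristic, there is a quadratic differential whose critical graph contains the punctures and cuts the surface into flat cylinders of height $1$, one along each boundary curve. By the length-area inequality, its area is at most $\sum1/\md A_i$ for any disjoint annuli $A_i$ parallel to the boundary curves.

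Write $V=\bigcup_iV_i^{n-m}$. Let $Q\subset\bigcup_iU^{n-m}_i$ be a finite set with at least two points in each disk, such that $Q\cup P^{n-m}$ contains the critical values of $H$. Apply Strebel's theorem to each $V_i^{n-m}\sm Q$ and to $\cbar\sm(\ol V\cup P^{n-m})$. We obtain a tree $T_i$ in each disk and a graph $T_\infty$ outside $V$. Let $\G$ be their union, with the marked points counted as vertices. The components of $\cbar\sm\G$ are annuli. An edge $e$ has a flat length $|e|$ and a {\bf collar} $[0,|e|]\times(-1/2,1/2)$. The collars have disjoint interiors, and Proposition \ref{prop:disks} gives
\begin{equation}\label{eq:length}
\sum_e|e|\le CW_n.
\end{equation}
Let $\widetilde S$ be the universal cover of the sphere minus the vertices of $\G$. It also covers the sphere minus the vertices of $H^{-1}(\G)$, which we call the upper sphere. The lifted edges cut $\widetilde S$ into strips, and the dual graph is a tree.

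\begin{lem}\label{lem:tube}
Fix $m$, numbers $a,M\ge1$ and an integer $q\ge2$. Consider a sequence of $n$ with $W=W_n\to\infty$ and $\#Q$ bounded. Let $\CC$ be a set of edges of $H^{-1}(\G)$, and suppose that
$$A(e):=1+\frac{\#\{\text{edges of $\CC$ over }e\}}{M}\quad\text{satisfies}\quad\sum_eA(e)^2|e|\le aW.$$
Let $\LL$ be a measurable set of leaves of a rectangle of $X^n$. Suppose that each of them meets $\CC$, and that its lift to $\widetilde S$ meets at least $2q$ different edges. Then
$$\limsup|\LL|/W\le4\sqrt{aM/q}.$$
\end{lem}
\begin{proof}
We pass to subsequences freely.

{\bf Step 1: Discard a bounded set of leaves.} Every leaf meets $H^{-1}(\partial V)$. So a leaf whose image meets a vertical side of a collar has flat length at least $1/4$ in the $1/4$-neighborhood of these sides. This neighborhood has bounded area, so such leaves have bounded measure.

Uniformize each annulus of $\cbar\sm\G$ as a cylinder of circumference $1$. A path in it that starts on the boundary and makes a full turn has length at least $1$ within distance $1$ of the boundary. So the leaves whose images contain such a path also have bounded measure. Discard both sets of leaves.

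{\bf Step 2: Pass to a limit.} Add a vertical segment in each of these cylinders. We may assume that the resulting cell decomposition, the covering $H$ and the set $\CC$ are combinatorially constant. Divide the edge lengths by $W$, and assume that they converge. A {\bf position} is an interior point of a limit edge, in $\G$, in the upper sphere, or in $\widetilde S$.

A {\bf passage} of a leaf is a maximal subpath in a lifted collar that meets the edge. It has flat length at least $1/2$. Record one point of the edge from each passage. Thus each leaf gives a sequence $(t_j)$ of points of $\widetilde S$, up to deck transformations of the upper sphere. By Cauchy--Schwarz, the flat length of a leaf has bounded integral with respect to $dx/W$. By Step 1, there are boundedly many choices for the edge of each passage, given the previous one. So the distributions of $(t_j)$ under $dx/W$ converge to a measure $\nu$ of total mass $\lim|\LL|/W$. The choices of points within passages do not affect the limit.

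Let $u\ge0$ be a continuous function on the limit edges of the upper sphere. Multiply the flat metric on the collars by $u$. The result has area $(\|u\|_2^2+o(1))W$, and the rectangle has area at most $W$. Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
\int\sum_ju(t_j)\,d\nu\le2\|u\|_2 .
\end{equation}
This extends to Borel functions. In particular, almost every sequence avoids the vertices, the edges of limit length zero, and any given countable set.

{\bf Step 3: Leaves continue uniquely.} Between consecutive passages a leaf runs in one strip. Call two distinct positions on the boundary of a strip {\bf partners} if, after a deck transformation over $\G$, they belong in some order to the support of the distribution of such consecutive pairs. Then the paths in the strip joining any neighborhoods of the two positions have width tending to infinity. The two widths of a quadrilateral are reciprocal, so two pairs of partners are never linked.

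Only countably many positions $t$ have two partners $t',t''$ in one strip. Indeed, choose three points of a countable dense set that separate $t,t',t''$ from each other. Since pairs are unlinked, these three points, taken in order, determine $t$. Ignore the exceptional positions.

Orient positions transversally. Define $\tau(t)$, when it exists, by crossing the strip in front of $t$ to its partner and continuing through that edge. The map $\tau$ is injective and commutes with deck transformations, so it also acts injectively on the oriented positions of $\G$. Almost every sequence $(t_j)$ is a walk along one orbit of $\tau$, possibly with pauses and reversals. It visits a position $t\in\CC$ and at least $2q$ distinct positions of $\widetilde S$. Hence, for one orientation of $t$, it visits the distinct positions $t,\tau t,\dots,\tau^{q-1}t$.

{\bf Step 4: Choose a test function.} For an oriented position $t\in\CC$, define its {\bf tube} to be $t,\tau t,\dots,\tau^rt$. Here $r$ is the first index with $A(t)+\dots+A(\tau^rt)\ge q$, and we stop earlier if $\tau$ is undefined. Note that $r<q$. On the upper sphere put $u=\min(A,q)$ on the union of the tubes, and $u=0$ elsewhere. By Step 3, $\sum_ju(t_j)\ge q$ almost surely.

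Let $y$ be an oriented position of $\G$. At most $MA(\tau^{-i}y)$ tubes start over $\tau^{-i}y$. They extend for $i$ steps only if $A(\tau^{-1}y)+\dots+A(\tau^{-i}y)<q$. So at most $M(A(y)+q)$ points of tubes lie over $y$. Counting both orientations,
$$\|u\|_2^2\le2M\int\min(A,q)^2(A+q)\le4Mq\int A^2\le4Mqa.$$
Now \eqref{eq:CS} bounds the mass of $\nu$ by $4\sqrt{aM/q}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounds}}
Suppose that $W_n$ is unbounded, and let $n\to\infty$ through the indices with $W:=W_n=1+\sum_i\ell_{n,i}$. By Lemma \ref{lem:thin}, $X^n$ has a rectangle of width at least $cW$. By Lemma \ref{lem:good} and the hypothesis, its leaves, apart from a set of bounded measure, meet light components of $(H_n^t)^{-1}(K^{n-t})$. By $(*)$, there is a rectangle $\mathcal R$ of width at least $c_1W$ with a layer in one light component $K'\not\subset K^n$. Choose $z_1,z_2\in K'$ on the two leaves that divide $\mathcal R$ into thirds. The constant $c_1$, and the constants $C$ below, do not depend on $m$.

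{\bf Step 1: The leaves are long.} Divide $\mathcal R$ as in Lemma \ref{lem:layers}. In each piece that is kept, replace the layers by nearby disjoint crosscuts lying in $H^{-1}(\bigcup U^{n-m}_i)$. Construct $\G$ from a set $Q$, with $\#Q\le C_m$, that contains $H(z_1)$, $H(z_2)$ and the images of the endpoints of these crosscuts.

Take a compact part of a leaf that passes all the crosscuts of its piece. In the universal cover of the sphere minus their endpoints, the piece lifts homeomorphically, and the crosscuts become nested lines separating the ends of this path. So every homotopic path meets the crosscuts in order. Consecutive crosscuts are separated by $H^{-1}(T_\infty)$, since each component of its complement contains exactly one component of $H^{-1}(K^{n-m})$. Thus every homotopic path crosses $H^{-1}(T_\infty)$ at least $N^{m/s}-2$ times. It follows that the lift of the leaf to $\widetilde S$ meets at least $2q$ edges, where $q=\lfloor N^{m/s}/2\rfloor-1$.

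{\bf Step 2: The leaves meet a graph $\CC$.} Write $H=H''\circ H'$ with $H'=H_n^{2b}$. Then $H'(K')=K_i^{n-2b}$ for a periodic light component $K_i$. Let $V''$ be the component of $(H'')^{-1}(V^{n-m}_i)$ containing $K_i^{n-2b}$. The preimage $T''$ of $T_i$ in the disk $V''$ is a tree. Consider its subtree spanned by $H'(z_1)$, $H'(z_2)$ and the critical values of $H'$ in $V''$. This subtree is a union of at most $C$ simple paths.

Let $\CC$ be the preimage of this subtree in the component of $(H')^{-1}(V'')$ containing $K'$. It is connected, because the subtree contains the critical values. It contains $z_1,z_2$ and is disjoint from $K^n$. So it meets every leaf in the first third of $\mathcal R$, or every leaf in the middle third. Together with Step 1, this gives a set $\LL$ as in Lemma \ref{lem:tube} with
\begin{equation}\label{eq:L}
|\LL|\ge c_1W/3-C_m.
\end{equation}

{\bf Step 3: The graph $\CC$ has few sheets.} Let $g$ and $\pi=\pi_{n-m}$ be as in Proposition \ref{prop:disks} for $K_i$. Put $r=m/b-2$, and note that $h(g)<b\sigma$. Let $\beta$ be a vertical crosscut of $V_i^{n-m}$ through an edge $e$ of $T_i$.

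Fix a simple path in $T''$, and extend its two ends to $\partial V''$ along vertical trajectories. Each lift of $e$ on this path is crossed by its own lift of $\beta$, which separates the two boundary points just obtained. By Proposition \ref{prop:disks}(1),(2), the number of these lifts is at most $\sep_r(\pi\circ\beta)$. Put $\rho=\varrho_r(\pi)\,|D\pi|$. If $\pi\circ\beta$ avoids $\Omega$, Proposition \ref{prop:count} yields
\begin{equation}\label{eq:sheets}
\#\{\text{edges of $\CC$ over }e\}\le M(1+\len_\rho\beta),\qquad M=Ce^{\sigma m}.
\end{equation}
By Proposition \ref{prop:disks}(2),(3), the area of $\rho$ is at most $\sum_{j\le r}\int|D\pi_{n-m+jb}|^2\le CmW$.

The map $\pi$ is conformal on the interior of $K_i^{n-m}$, so the crosscuts $\beta$ for which $\pi\circ\beta$ meets $\Omega$ have width at most $C$. If $|e|\ge2C$, we can therefore choose $\beta$ satisfying \eqref{eq:sheets} such that $|e|(\len_\rho\beta)^2$ is at most a constant times the $\rho$-area of the union of the crosscuts through $e$. These unions are disjoint. The shorter edges contribute at most $C_m$ to the sum below. With \eqref{eq:length}, we obtain, for large $n$,
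$$\sum_eA(e)^2|e|\le CmW.$$

Now Lemma \ref{lem:tube} and \eqref{eq:L} give
$$c_1\le C\sqrt{m\,e^{\sigma m}N^{-m/s}}.$$
By \eqref{eq:sigma}, this is false for large $m$. \hfill$\square$

\section{Realization}\label{sec:real}
By Theorem \ref{thm:bounds} and Proposition \ref{prop:disks}, the maps $\varphi_n|_K$ extend to uniformly quasiconformal embeddings $\chi_n$ of a fixed neighborhood of $K$ into $\cbar\sm P^n$. Near a periodic component we take $\chi_n=\pi_n^{-1}\circ\zeta$, and near the other components we lift. Then $H_n^b\circ\chi_n=\chi_{n-b}\circ F^b$ on a fixed neighborhood of $K$. Put $\chi_n=\varphi_n$ on $P$.

\subsection{Compactness}
\begin{lem}\label{lem:compact}
The maps $H_n^1$ lie in a compact set of rational maps of degree $\deg F$, and every limit of the maps $\chi_n$ is an embedding.
\end{lem}
\begin{proof}
We follow \cite{DH93}. Let $Z_0$ consist of $P$ and three points of each $K_i$. Let $Z$ be the union of $Z_0$, $F(Z_0)$ and the critical values. Normalize $\chi_n$ by a M\"obius map at the three points of $K_i$. Then the maps $\chi_n$ near $K_i$ form a compact family, so a small disk centered on $K_i^n$ contains at most one point of $\varphi_n(Z)$. It follows that an essential round annulus in $\cbar\sm\varphi_n(Z)$ lies in $X^n$, once subannuli of bounded modulus are removed at its two ends.

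Let $M_n(\gamma)$ be the largest modulus of an annulus in $X^n$ homotopic to $\varphi_n(\gamma)$. If it is large, take a round subannulus, and cut it along the circles through the preimages of $\varphi_{n-1}(Z)$. Each piece of large modulus determines a short geodesic in the complement of these preimages. This geodesic covers a short simple geodesic of $\cbar\sm\varphi_{n-1}(Z)$. The collar theorem and the previous paragraph give
$$M_n(\gamma)\le\sum_\beta a_{\gamma\beta}M_{n-1}(\beta)+C,$$
where the sum runs over boundedly many curves $\beta$.

Only finitely many transition matrices of multicurves occur, and all have spectral radius less than $1$. Choose $r$ such that their $r$-th powers have norm at most $1/2$ for the maximum norm. The curves for which $M_{n-j}$ is sufficiently large for some $j\le r$ form a multicurve, since the maps $\psi_n$ are $\kappa$-quasiconformal. Hence
$$\max_\gamma M_n(\gamma)\le\tfrac12\max_\gamma M_{n-r}(\gamma)+C.$$
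So the moduli are bounded, and the points of $\varphi_n(Z)$ stay apart. This gives the claim about $\chi_n$. Rational maps of fixed degree whose critical values stay apart form a compact family up to precomposition by M\"obius maps. Our normalization fixes three preimages of $\varphi_{n-1}(Z)$, if we include the normalizing points in $Z_0$. This gives the claim about $H_n^1$.
\end{proof}

A {\bf chain} is a limit $(f_j,\hat\chi_j)_{j\ge0}$ of $(H^1_{n-j},\chi_{n-j})_{j\ge0}$ along a sequence $n\to\infty$. The chains form a compact shift-invariant set. Write $\hat K_j=\hat\chi_j(K)$, $\hat P_j=\hat\chi_j(P)$, and $\hat X_j$ for the complement of their union. The compositions of the $f_j$ have the same local degrees over these sets as the iterates of $F$. The next lemma adapts the line field arguments of \cite[\S3]{McM} and \cite{MM}.

\begin{lem}\label{lem:field}
Let $\mu_j$ be Beltrami differentials with $|\mu_j|\le1$ and $f_j^*\mu_{j+1}=\mu_j$. Suppose that $\mu_j$ vanishes a.e.\ on $\hat K_j$, and on disks of fixed radius about the points of $\hat P_j$ that belong to critical cycles of $F$. Then $\mu_j=0$ for all $j$.
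\end{lem}
\begin{proof}
Consider an orbit that never enters $\hat K_j\cup\hat P_j$ or these disks. It cannot converge to $\hat K_j$, because orbits of $F$ outside $K$ leave a neighborhood of $K$. It cannot converge to a non-critical cycle of $\hat P_j$: by the Schwarz lemma, the length of the horocycle of $\hat X_j$ through the orbit does not decrease near such a cycle. So the orbit returns infinitely often to a definite distance from $\hat K_j\cup\hat P_j$. Each $f_j$ expands the hyperbolic metrics of the $\hat X_j$, by a definite factor at such returns. Thus disks of definite size at the returns pull back univalently to shrinking neighborhoods of the initial point.

Suppose that some $\mu_j\ne0$. Apply this to a point of approximate continuity at which $\mu_j\ne0$. Pass to a limit of the shifted chains, and to weak limits of the differentials. We obtain a new chain with invariant differentials, which vanish on the interior of $\hat K_j$ and on the disks. Moreover, $\mu_0$ is a nonzero constant in a univalent coordinate on some disk $\Delta$.

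Some point of $\Delta$ is mapped to $\partial\hat K_j$ or has an orbit as in the first paragraph. In either case the compositions are not normal on $\Delta$. Zalcman's lemma and one more passage to the limit give a chain and a nonconstant meromorphic function $\Phi_0$ on $\mathbb C$ such that $\Phi_0^*\mu_0$ is a nonzero constant. The same holds for $\Phi_j^*\mu_j$, where $\Phi_j=f_{j-1}\circ\dots\circ f_0\circ\Phi_0$.

Any two local inverse branches of $\Phi_j$ differ by a map with real derivative, that is, by $z\mapsto\alpha z+\beta$ with $\alpha$ real. Hence $\Phi_j$ is the universal covering of a parabolic orbifold on the sphere, whose punctures are the omitted values. Each $f_j$ is a covering between these orbifolds. So, for every $r$, the local degrees of $F^r$ divide the weights of a parabolic orbifold. Then $F$ is PCF with parabolic orbifold, contrary to the hypothesis.
\end{proof}

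\subsection{Proof of Theorems \ref{thm:general} and \ref{thm:main}}
\noindent{\bf Step 1: The chain is constant.} Choose $n\to\infty$ so that a chain is obtained and $\psi_{n-j}\to\hat\psi_j$ for every $j$. Then $f_j\circ\hat\psi_j=\hat\psi_{j+1}\circ f_{j+1}$. So the Beltrami coefficients of the $\hat\psi_j$ are invariant under the shifted chain.

We have $\hat\psi_j\circ\hat\chi_{j+1}=\hat\chi_j$ on $K\cup P$. By weak convergence of derivatives, $\bar\partial\hat\chi_j=0$ a.e.\ on $K$. So the coefficient of $\hat\psi_j$ vanishes a.e.\ on $\hat K_{j+1}$. All $\varphi_n$ are conformal on a fixed invariant neighborhood of the critical cycles in $P$. At a point $z$ of such a cycle, Lemma \ref{lem:compact} gives
$$|\varphi_{n-1}'(F(z))|\asymp|\varphi_n'(z)|^{\deg_zF}.$$
Thus $\log|\varphi_n'(z)|$ is bounded, and $\psi_n$ is conformal on disks of fixed radius about these points. By Lemma \ref{lem:field} and the normalization, every $\hat\psi_j$ is the identity. Hence all $f_j$ equal one rational map $f$, and all $\hat\chi_j$ agree on $K\cup P$ with one map $\chi$.

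\noindent{\bf Step 2: The map $f$ realizes $F$.} For large $n$ in the sequence, choose a quasiconformal map $\xi$ close to the identity with $\xi\circ\chi_{n-1}=\hat\chi_1$ near $K$ and on $P$. It lifts to a map $\xi'$ close to the identity with $\xi\circ H_n^1=f\circ\xi'$. Put $\phi_0=\xi\circ\varphi_{n-1}$ and $\phi_1=\xi'\circ\varphi_n$. Then $\phi_0\circ F=f\circ\phi_1$. By uniqueness of lifts near $K$ and on $P$, both maps equal $\chi$ on $K\cup P$.

The map $\phi_1\circ\phi_0^{-1}=\xi'\circ\psi_n\circ\xi^{-1}$ is close to the identity and fixes $\chi(K\cup P)$ pointwise. So it fixes the ideal boundary of the complement, and preserves the classes of a finite filling system of arcs with fixed endpoints. By \cite{EM} it is isotopic to the identity rel $\chi(K\cup P)$.

It remains to make $\phi_0=\phi_1$ near $K$. The relation $f^{jb}\circ\hat\chi_0=\hat\chi_{jb}\circ F^{jb}$ shows that the external map of $f$ along $\chi(K)$ is expanding. Pulling back fundamental annuli as in \cite[Chapter I]{DH85}, we extend $\chi|_K$ to a quasiconformal conjugacy from $F$ to $f$ near $K$. Change $\phi_0$ by an isotopy rel $K\cup P$ so that it equals this conjugacy near $K$. Its lift $\phi_1$ then does too.

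\noindent{\bf Step 3: Uniqueness.} Let $f$ and $\tilde f$ be two realizations. They are equivalent by a quasiconformal map $h_0$ which is conformal a.e.\ on $\chi(K)$. We may take it to be conformal near the critical cycles in $\chi(P)$. Its successive lifts $h_n$ have the same dilatation and agree on $\chi(K\cup P)$. The proof of Lemma \ref{lem:field} applies to the constant sequence $f_j=f$ and the coefficients of the limits of $h_{n-j}$. So these limits are M\"obius maps. They agree on $\chi(K)$, so they coincide and conjugate $f$ to $\tilde f$.

This proves Theorem \ref{thm:general}. In Theorem \ref{thm:main}, necessity is Lemma \ref{lem:nec}. For sufficiency, Lemma \ref{lem:omega} shows that every component is light, and that Theorem \ref{thm:general} applies with $t=3k+2p-6$. \hfill$\square$

\section{Tuning and an example}
\subsection{Proof of Theorem \ref{thm:tuning}}
Let $R:U\to V$ be a polynomial-like restriction with filled Julia set $\ol D$, where $V$ is a small neighborhood of $\ol D$. Replace $R|_U$ by a quasiregular map with the same boundary values. We require it to be conformally conjugate to $g$ near a copy $K_D$ of $K(g)$ containing the center of $D$, and to be unbranched off $K_D$. The resulting map $F$ is a {\bf formal tuning}, and a realization of $F$ is the {\bf tuning} of $R$ with $g$.

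In case (1) put $K=K_D$, and in case (2) put $K=K_D\cup K^\flat$. Let $P=P_R\sm K$, enlarged in case (2) by a preimage of $K^\flat$ if $k+p<3$. With $\ol D$ in place of $K_D$, the map $R$ is itself a combination. The maps $F$ and $R$ agree over $\cbar\sm V$, so they lift homotopy classes of curves and arcs in the same way. The orbifold of $R$ is hyperbolic, since $\#P_R\ge3$ and a Chebyshev polynomial has no primitive Fatou domain. By Lemma \ref{lem:nec}, $F$ has no Thurston obstruction and no Levy arc.

In case (1), $3k+2p-6=2\#P_R-5$. Suppose that the orbifold of $F$ is parabolic. Since $p\ge2$, either $g=z^d$ and the orbifold of $R$ is parabolic, or $g$ is a Chebyshev polynomial up to sign and $h(g)=\log d$. Both are excluded, so Theorem \ref{thm:main} applies.

In case (2), $K^\flat$ contains a periodic critical point, since a PCF polynomial without one has positive core entropy. This point has a non-periodic iterated preimage, so the orbifold of $F$ is hyperbolic. Take $V$ disjoint from the orbit of $K'$, and let $K'\subset F^{-t'}(K^\flat)$. Every essential arc with an end on $K_D$ meets $K'$.

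Let $\alpha$ be $(s_0+t')$-simple, with $s_0$ as in Lemma \ref{lem:omega}. It meets a component of $F^{-s_0}(K)$. If this component lies over $K^\flat$, it is light. Otherwise $F^{s_0}(\alpha)$ contains an essential arc ending on $K_D$, so $\alpha$ meets $F^{-s_0}(K')$, whose components are light. Thus Theorem \ref{thm:general} applies. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:sharp}}
We use a flapped pillow, as in \cite{BHI}. Glue two copies of $[0,1]^2$ along their boundaries, and consider the Latt\`es map induced by $(x,y)\mapsto(2x,2y)$. Blow up the segment $\{1/2\}\times[1/2,1]$ on the front face in the sense of \cite{PT}. That is, slit along this segment and insert a disk, mapped homeomorphically onto the complement of the right edge. We obtain a quasiregular map $F$ of degree five whose post-critical set consists of the four corners. The ends of the slit have local degree three, so the orbifold is hyperbolic.

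Let $K$ be the bottom edge and $P$ the two top corners. Near $K$ the map is quadratic-like and hybrid equivalent to $z^2-2$. So $(F,K,P)$ is a combination with $3k+2p-6=1$ and core entropy $\log2$.

The only essential curve in $X$ is the horizontal one. Its two essential preimages have degrees $2$ and $3$, so its eigenvalue is $5/6$. Every essential arc meets the top edge, which is mapped to $K$. So there is no Thurston obstruction in $X$ and no Levy arc.

On the other hand, the vertical curve $x=1/2$, which crosses $K$, has the preimages $x=1/4$ and $x=3/4$. Both have degree $2$ and are isotopic to it rel the corners. A realization of $F$ would thus be a PCF rational map with hyperbolic orbifold and a curve of eigenvalue one. This contradicts Theorem \ref{thm:mcm}. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{BHI} M. Bonk, M. Hlushchanka and A. Iseli, Eliminating Thurston obstructions and controlling dynamics on curves, \emph{Ergodic Theory Dynam. Systems} 44 (2024).
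\bibitem{BS} H. Bruin and D. Schleicher, Hausdorff dimension of biaccessible angles for quadratic polynomials, arXiv:1205.2544.
\bibitem{CPT} G. Cui, W. Peng and L. Tan, Renormalizations and wandering Jordan curves of rational maps, \emph{Comm. Math. Phys.} 344 (2016).
\bibitem{CT11} G. Cui and L. Tan, A characterization of hyperbolic rational maps, \emph{Invent. Math.} 183 (2011); arXiv:math/0703380.
\bibitem{CT18} G. Cui and L. Tan, Hyperbolic-parabolic deformations of rational maps, \emph{Sci. China Math.} 61 (2018).
\bibitem{CYY} G. Cui, F. Yang and L. Yang, Decomposition of rational maps by stable multicurves, arXiv:2309.03464.
\bibitem{DPU} M. Denker, F. Przytycki and M. Urba\'nski, On the transfer operator for rational functions on the Riemann sphere, \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{DH85} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, \emph{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985).
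\bibitem{DH93} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993).
\bibitem{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients, arXiv:2209.02800.
\bibitem{DL} D. Dudko and Y. Luo, Sierpinski carpet hyperbolic components of disjoint type are bounded, arXiv:2509.25658.
\bibitem{EM} C. Earle and C. McMullen, Quasiconformal isotopies, in \emph{Holomorphic Functions and Moduli I}, Springer, 1988.
\bibitem{Kahn} J. Kahn, A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics, arXiv:math/0609045.
\bibitem{MM} G. Martin and V. Mayer, Rigidity in holomorphic and quasiregular dynamics, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem{McM} C. McMullen, \emph{Complex Dynamics and Renormalization}, Princeton University Press, 1994.
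\bibitem{MS} P. Meerkamp and D. Schleicher, Hausdorff dimension and biaccessibility for polynomial Julia sets, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{P} K. Pilgrim, \emph{Combinations of Complex Dynamical Systems}, Lecture Notes in Math. 1827, Springer, 2003.
\bibitem{PT} K. Pilgrim and L. Tan, Combining rational maps and controlling obstructions, \emph{Ergodic Theory Dynam. Systems} 18 (1998).
\bibitem{SW} W. Shen and Y. Wang, Primitive tuning via quasiconformal surgery, arXiv:2010.05199.
\bibitem{St} K. Strebel, \emph{Quadratic Differentials}, Springer, 1984.
\bibitem{W} X. Wang, A decomposition theorem for Herman maps, arXiv:1203.5563.
\bibitem{WZ} P. Wu and G. Zhang, Gluing polynomials along the circle, arXiv:2511.10042.
\bibitem{Z} G. Zhang, Dynamics of Siegel rational maps with prescribed combinatorics, arXiv:0811.3043.
\bibitem{ZJ} G. Zhang and Y. Jiang, Combinatorial characterization of sub-hyperbolic rational maps, \emph{Adv. Math.} 221 (2009).
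\end{thebibliography}
\end{document}
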